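\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,{\rm d}}

\begin{document}

\title[Large deviations and the sixth moment of the zeta function]{Upper bounds for the large deviations and the sixth moment of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an unconditional upper bound for deviations of $\log|\zeta(\frac12+it)|$ of order $\log T$. It implies
\[
\int_0^T|\zeta(\tfrac12+it)|^6\rd t\ll_\eps T^{25/21+\eps}.
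\]
The exponent $\frac54$, which follows from Heath-Brown's twelfth moment bound of 1978, was recently lowered to $\frac54-\frac1{60}$ by de Faveri and Pandey. Ours is $\frac54-\frac5{84}$. The proof turns the large values into a bilinear exponential sum over a sparse set, and estimates this sum by a weighted Fourier restriction inequality in the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moments of the Riemann zeta function on the critical line are governed by the measures of its level sets. Lower bounds of the expected order are known for both. Arguin and Creighton \cite{AC} proved, for every $\alpha>0$, that $\log|\zeta(\frac12+it)|$ exceeds $\alpha\log\log T$ on a proportion of $[0,T]$ that is at least of Gaussian order. From this they recovered the lower bounds of \cite{RS,HS} for the $2\alpha$-th moment.

The matching upper bounds, for the level sets \cite{AB} and for the moments \cite{HRS}, stop at $\alpha=2$ unless the Riemann Hypothesis is assumed \cite{Sou,Har,ABR}. For every $\alpha>2$, the best unconditional bound for the $2\alpha$-th moment exceeds the conjectured size by a power of $T$. The loss comes from deviations of order $\log T$, which are the subject of this paper.

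\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\eps>0$. For all $T\ge2$ and $V\ge0$,
\[
\frac1T\left|\left\{t\in[0,T]:\log|\zeta(\tfrac12+it)|>V\right\}\right|\ll_\eps T^{4/21+\eps}e^{-6V}.
\]
\end{thm}

The fourth moment and Heath-Brown's twelfth moment \cite{HB78} bound the left side by $T^\eps\min(e^{-4V},Te^{-12V})$. Theorem \ref{thm:main} improves on both when $e^V=T^\sigma$ with $\frac2{21}<\sigma<\frac{17}{126}$. The two classical bounds meet at $e^V=T^{1/8}$, where they allow a level set of measure $T^{1/2+\eps}$. We obtain $T^{37/84+\eps}$. Integrating over the level sets gives the following.

\begin{cor}\label{cor:six}
For every $\eps>0$ and $T\ge2$,
\[
\int_0^T|\zeta(\tfrac12+it)|^6\rd t\ll_\eps T^{25/21+\eps}.
\]
\end{cor}

Interpolation between the fourth and twelfth moments gives the exponent $\frac54$. This was first improved by de Faveri and Pandey \cite{dFP}, who obtained $\frac{37}{30}=1.2333\ldots$; see \cite{MZ} for related work on Dirichlet $L$-functions to prime power moduli. Our exponent is $\frac{25}{21}=1.1904\ldots$, and its proof does not use their estimates. De Faveri and Pandey also saved $520/445121=0.0011\ldots$ in the exponent of the twelfth moment, by combining their large value estimates with exponent pairs. The same deduction now saves about twice as much.

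\begin{cor}\label{cor:high}
For every $\eps>0$ and $T\ge2$,
\[
\int_0^T|\zeta(\tfrac12+it)|^8\rd t\ll_\eps T^{92/63+\eps},\qquad
\int_0^T|\zeta(\tfrac12+it)|^{12}\rd t\ll_\eps T^{2-17/7077+\eps}.
\]
\end{cor}

The conjectured exponent is $1$ for every moment, and we do not reach it. In particular, Theorem \ref{thm:main} gives no new information at the scale $V\asymp\log\log T$.

\subsection{Bilinear sums beyond the square-root barrier}

Heath-Brown's method starts from Atkinson's formula and the Hal\'asz--Montgomery inequality. In its simplest case it leads to a sum
\[
\sum_{u,b\in W}\beta_u\beta'_b\,e^{2iT\phi(u,b)},\qquad|\beta_u|,|\beta'_b|\le1,
\]
where $W\subset[1,2]$ is a rescaled set of large values. Orthogonality bounds this sum by $|W|T^{1/2}$, and any power saving improves on the fourth moment. The trivial bound $|W|^2$ saves a power only when $|W|$ is smaller than $T^{1/2}$. For $\phi(u,b)=ub$ nothing more is true, since $W$ may be an arithmetic progression.

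The actual phase satisfies $\partial_u\partial_b\log\phi_{ub}\ne0$. To use this, we apply the Cauchy--Schwarz inequality and regard each pair $(b,b')$ of nearby elements of $W$ as a point of the plane. The sum over $u$ becomes an oscillatory integral operator evaluated at that point, and the condition on $\phi$ is exactly H\"ormander's curvature condition for this operator. Decoupling then limits the number of points where the operator is large. This passage to a planar restriction problem is the main idea of the paper.

\subsection{Organisation of the proof}

Section \ref{sec:method} reduces Theorem \ref{thm:main} to the bilinear estimate in Proposition \ref{prop:bilinear}. The reduction follows \cite{HB78}, except that we keep the phase of the kernel. A theorem of Iwaniec \cite{Iwa} ensures that the large values are spread out at scales slightly above $T^{1/2}$. Proposition \ref{prop:bilinear} is proved in Section \ref{sec:bilinear} from a weighted restriction inequality, Proposition \ref{prop:restriction}.

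That inequality is proved in Appendices \ref{app:restriction} and \ref{app:decoupling} by combining two known techniques. One is the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{GMW} for a related form and \cite{ILX} for variable coefficients. The other is the high--low method of Guth, Solomon and Wang \cite{GSW}. Refined decoupling was applied to weighted restriction estimates by Carbery, Iliopoulou and Wang \cite{CIW}. We prove the versions we need, quoting only the Bourgain--Demeter theorem for the parabola \cite{BD}.

\subsection{Notation}

We write $A\lesssim B$ if $A\ll_\eps T^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_C(T^{-C})$ for every $C$. We take $T$ large and put
\[
\cZ(t)=|\zeta(\tfrac12+it)|^2,\qquad\tau=T^{1/42},\qquad v=\tau^8=T^{4/21}.
\]
The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-i\xi x}\rd x$. Fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and let $\psi(\xi)=\chi(\xi)-\chi(2\xi)$. Fix also an even Schwartz function $\varrho\ge0$ with $\varrho\ge1$ on $[-2,2]$ and with $\widehat\varrho$ supported in $[-1,1]$. A function has \emph{bounded derivatives} if it and each of its derivatives are bounded independently of all parameters.

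\section{Method of Proof}\label{sec:method}

\subsection{Mean values of the zeta function}

We use the following classical estimates; see \cite[Chapters 5, 7 and 15]{Ivic}:
\begin{gather}
\int_0^T\cZ(t)^2\rd t\lesssim T,\label{eq:fourth}\\
\int_{t-H}^{t+H}\cZ(x)\rd x\lesssim H\qquad(|t|\le3T,\ T^{1/3}\le H\le T^3),\label{eq:second}\\
\cZ(t)\ll\log t\,\Big(1+\int_{|x|\le\log^2t}\cZ(t+x)\rd x\Big)\qquad(t\ge2).\label{eq:local}
\end{gather}
Iwaniec's theorem \cite[Theorem 4]{Iwa} states that if $T^{1/2}<G\le T$ and the points $t_1,\dots,t_j\in[T,2T]$ are $G$-separated, then
\begin{equation}\label{eq:iwaniec}
\sum_{i\le j}\int_{t_i}^{t_i+G}\cZ(t)^2\rd t\lesssim jG+T(j/G)^{1/2}.
\end{equation}
Finally, we need Atkinson's formula in the smoothed form of \cite[Theorem 4.1]{Mot}. Let $f$ be entire, real on $\R$, and rapidly decreasing in every horizontal strip. Put $f_c(\xi)=\int f(x)\cos(\xi x)\rd x$ and $\lambda(y)=\log(1+1/y)$. Then
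\begin{multline}\label{eq:atkinson}
\int_\R\cZ(x)f(x)\rd x=\int_\R\Big(\operatorname{Re}\frac{\Gamma'}{\Gamma}(\tfrac12+ix)+2\gamma-\log2\pi\Big)f(x)\rd x+2\pi\operatorname{Re}f(\tfrac i2)\\
+4\sum_{n\ge1}d(n)\int_0^\infty\frac{f_c(\lambda(y))}{\sqrt{y(y+1)}}\cos(2\pi ny)\rd y.
\end{multline}

\subsection{The bilinear sums}

For an integer $m\ge1$ put $Q=2T/m$ and
\begin{equation}\label{eq:phi}
\phi_m(u,b)=\int_1^u\!\int_1^b\Big(1+\frac{\sinh^2\log(y/x)}{m^2}\Big)^{-1/2}\rd y\rd x.
\end{equation}
For a finite set $W\subset[1,\sqrt2]$ define
\[
\cB_m(W)=\sup_{|\beta_u|,|\beta'_b|\le1}\Big|\sum_{u,b\in W}\beta_u\beta'_b\,e^{iQ\phi_m(u,b)}\Big|.
\]
These sums control the part of $\cZ$ with frequencies of size $1/K$.

\begin{lem}\label{lem:halasz}
Let $K\ll T^{1/3}$ exceed a sufficiently large constant, and let $1\le K_1\le2K$. Put $g=\cZ*k$, where $\widehat k(\xi)=\psi(K\xi)\widehat\varrho(K_1\xi)$. Let $\cW\subset[T,2T]$ be $K$-separated and $W=\{\sqrt{t/T}:t\in\cW\}$. Then
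\[
\Big(\sum_{t\in\cW}|g(t)|\Big)^2\lesssim|W|^2+\frac{T|W|}{K^3}+\frac{T^{1/2}}{K^2}\sum_{1\le m\le2K}\frac{\cB_m(W)}{m^{1/2}}.
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:atkinson} to $f(x)=k(x-t)$, for which $f_c(\xi)=\widehat k(\xi)\cos(t\xi)$. This gives
\[
g(t)=O(\log T)+\sum_{n\ge1}\frac{d(n)}K\int w(y/K)\cos(t\lambda(y))\cos(2\pi ny)\rd y,
\]
where $w$ is real, is supported in $[\frac14,2]$ and has bounded derivatives. Since $t\lambda'(y)\ll T/K^2$, integration by parts shows that the terms with $n$ beyond a large multiple of $T/K^2$ have a negligible sum. Let $\beta_t$ be the sign of $g(t)$, and consider the periodic function
\[
\mathcal G(y)=\frac1K\sum_{j\in\Z}\sum_{t\in\cW}\beta_t\,w\Big(\frac{y+j}K\Big)e^{it\lambda(y+j)}.
\]
The coefficient of $d(n)$ in $\sum_t\beta_tg(t)$ is bounded in terms of the Fourier coefficients of $\mathcal G$ at $\pm n$. By the Cauchy--Schwarz inequality and Parseval's identity,
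\begin{equation}\label{eq:parseval}
\Big(\sum_{t\in\cW}|g(t)|\Big)^2\lesssim|W|^2+\frac T{K^2}\int_0^1|\mathcal G|^2
=|W|^2+\frac T{K^3}\sum_{|m|\le2K}\sum_{t,t'\in\cW}\beta_t\beta_{t'}I_m(t,t'),
\end{equation}
where
\[
I_m(t,t')=\frac1K\int w\Big(\frac yK\Big)w\Big(\frac{y+m}K\Big)e^{i(t'\lambda(y+m)-t\lambda(y))}\rd y.
\]
We have $I_0(t,t')\ll(1+|t-t'|/K)^{-2}$, so $m=0$ contributes $O(T|W|/K^3)$. By symmetry it remains to treat $m\ge1$.

Put $\theta=m/K$ and change variable to $z=K\lambda(y)\asymp1$. The phase becomes
\[
\frac{t'm}{K^2}\big(\sigma z-\Psi(z)\big),\qquad\sigma=\frac{1-t/t'}\theta,\qquad\Psi(z)=\frac{K^2}m\big(\lambda(y)-\lambda(y+m)\big).
\]
Here $\Psi(z)=z^2/(1+\theta z)+O(1/K)$ in every $C^j$ norm, so $\Psi'\asymp1$ and $\Psi''\asymp1$. By stationary phase,
\begin{equation}\label{eq:stationary}
I_m(t,t')=\frac K{\sqrt{t'm}}A(\sigma)e^{i\mathcal C(t,t')}+O\big(K^3(Tm)^{-3/2}\big).
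\end{equation}
The function $A$ depends only on $w$, $m$ and $K$, has bounded derivatives, and is supported on positive $\sigma\asymp1$. The function $\mathcal C$ is the critical value of the phase. The error term contributes $O(|W|^2T^{-1/2})$ to \eqref{eq:parseval}. On $[T,2T]^2$ we may write $A(\sigma)$ as a function of $\theta^{-1}\log(t'/t)$ with bounded support and bounded derivatives. By Fourier inversion it is therefore a superposition of functions $(t'/t)^{i\xi}$ of total mass $O(1)$.

It remains to identify $\mathcal C$. For $t'>t$ the critical point is the positive root of the quadratic
\[
P(y)=t'y(y+1)-t(y+m)(y+m+1),
\]
whose discriminant is $4m^2tt'+(t'-t)^2$. We have $\partial_t\mathcal C=-\lambda(y)$ and $\partial_{t'}y=-y(y+1)/P'(y)$. Hence
\[
\partial_t\partial_{t'}\mathcal C=-1/P'(y)=-\big(4m^2tt'+(t'-t)^2\big)^{-1/2}.
\]
With $t=Tu^2$ and $t'=Tb^2$, this says that $\partial_u\partial_b(\mathcal C+Q\phi_m)=0$ on the convex region $u<b$. So $\mathcal C$ differs from $-Q\phi_m(u,b)$ by the sum of a function of $u$ and a function of $b$. The main term of \eqref{eq:stationary} thus contributes $O(K(Tm)^{-1/2}\cB_m(W))$ to the sum over $t$ and $t'$.
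\end{proof}

For a nonempty finite set $W$, let $n(s)$ be the largest number of its points in an interval of length $s/T$. Then
\begin{equation}\label{eq:doubling}
n(s)\le n(s')\ll(s'/s)\,n(s)\qquad(s\le s').
\end{equation}
We call $W$ \emph{uniform} if, for every $u\in W$ and $1\le s\le T$, there are $\gtrsim n(s)$ points of $W$ within $s/T$ of $u$. The next lemma is a standard pigeonholing argument.

\begin{lem}\label{lem:uniform}
Every nonempty set $W\subset[1,\sqrt2]$ with $|W|\ll T$ has a uniform subset of size $\gtrsim|W|$.
\end{lem}

\begin{proof}
Let $D=2^{\lceil\sqrt{\log T}\rceil}$, and take nested partitions into intervals of length $D^j/T$ for $1\le D^j\le T$. For $j=0,1,\dots$ in turn, sort the intervals of length $D^j/T$ into dyadic classes by the number of remaining points they contain. Keep the class that holds the most points. The total loss is a factor $(\log T)^{O(\sqrt{\log T})}\lesssim1$. Later steps keep or delete each shorter interval as a whole. So, in the end, all occupied intervals of a given length have the same number of points up to a factor $2$. The intermediate scales cost a further factor $O(D)\lesssim1$.
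\end{proof}

Our main estimate saves a factor $K$ over the bound from orthogonality.

\begin{prop}\label{prop:bilinear}
Let $1\le K\le\tau^{10/3}$ and $1\le m\le2K$, and put
\[
R=\frac T{K^3v^2},\qquad G=(TK)^{1/2}.
\]
Let $W\subset[1,\sqrt2]$ be uniform, and suppose that
\begin{equation}\label{eq:hyp}
|W|\ll R,\qquad n(K)\ll1,\qquad n(s)\ll\frac s{K^2v^2}\quad(s\ge G).
\end{equation}
Then $\cB_m(W)\lesssim RK^{-1}(T/m)^{1/2}$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

For $U>0$, let $\cW_0$ be the set of integers $t\in[T,2T]$ with $\int_t^{t+1}\cZ\ge U$. We will prove that
\begin{equation}\label{eq:count}
|\cW_0|\lesssim Tv/U^3.
\end{equation}
This implies the theorem. Indeed, we may assume that $e^{6V}\ge v$. By \eqref{eq:local}, a point $t\le T$ with $\cZ(t)>e^{2V}$ then lies within $O(\log^2T)$ of an integer $t'$ with $\int_{t'}^{t'+1}\cZ\gtrsim e^{2V}$. We apply \eqref{eq:count} on each dyadic range.

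Fix a small $\eta>0$. If $U\le vT^{2\eta}$, then \eqref{eq:fourth} gives $|\cW_0|\lesssim T/U^2\le T^{1+2\eta}v/U^3$. Otherwise let $K_0\gg T^\eta$ be a power of two with $U\asymp K_0vT^\eta$, and suppose that
\begin{equation}\label{eq:contrary}
|\cW_0|\ge\frac{T^{1+\eta}}{K_0^3v^2}\asymp\frac{T^{1+4\eta}v}{U^3}.
\end{equation}
It suffices to derive a contradiction for large $T$. Note that $K_0\le T^{1/3}$ by \eqref{eq:second}.

\smallskip\noindent\emph{Step 1: removing crowded intervals.}
Cover the integers of $[T,2T]$ by consecutive half-open intervals with integer endpoints and length $G_0=\lceil(TK_0)^{1/2}\rceil$. Suppose that $j$ of them contain more than $G_0/(K_0v)^2$ points of $\cW_0$ each, and $P$ points in all. Then $jG_0\ll T^{-2\eta}PU^2$. By \eqref{eq:iwaniec},
\[
PU^2\lesssim T^{-2\eta}PU^2+T(PU^2)^{1/2}/G_0.
\]
So $P\lesssim T/(K_0U^2)$, and $P=o(|\cW_0|)$. We discard these points.

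\smallskip\noindent\emph{Step 2: choosing a frequency.}
For each remaining $t$, let $K_1$ be the largest power of two such that $[t-K_1,t+K_1]$ contains at least $K_1/K_0$ points of $\cW_0$. Then $K_0\le K_1\le2TK_0$. Keep the points with the most common value of $K_1$. For these points, maximality gives
\begin{equation}\label{eq:stopping}
|\cW_0\cap[t-s,t+s]|\le8s/K_0\qquad(s\ge K_1/2),
\end{equation}
while
\begin{equation}\label{eq:large}
\frac1{K_1}\int\cZ(x)\varrho\Big(\frac{x-t}{K_1}\Big)\rd x\ge\frac U{K_0}\gg vT^\eta.
\end{equation}
By \eqref{eq:second} we must have $K_1<T^{1/3}$. Let $K_*\asymp T^{1/3}$ be a power of two. Decompose the Fourier multiplier in \eqref{eq:large} as
\[
\widehat\varrho(K_1\xi)=\chi(K_*\xi)\widehat\varrho(K_1\xi)+\sum_{K_1/2\le K<K_*}\psi(K\xi)\widehat\varrho(K_1\xi),
\]
where $K$ runs over powers of two. The first term contributes $\lesssim1$, by \eqref{eq:second}. Hence there is one $K\ge K_1/2$ for which the function $g$ of Lemma \ref{lem:halasz} satisfies
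\begin{equation}\label{eq:glarge}
|g(t)|\ge vT^{\eta/2}
\end{equation}
at no fewer than $T^{1+\eta/2}/(K_0^3v^2)$ of our points.

\smallskip\noindent\emph{Step 3: thinning.}
List these points in increasing order. Take every $q$-th one, starting with the first, where $q=\lceil100(K/K_0)^3\rceil$. Stop when $R'=\lceil T/(K^3v^2)\rceil$ points have been taken; there are enough points to do so. Since $q>8K/K_0$, the chosen points are $K$-separated by \eqref{eq:stopping}. By Step 1, an interval of length $s\ge(TK)^{1/2}$ contains
\[
\ll1+\frac s{qK_0^2v^2}\ll1+\frac s{K^2v^2}
\]
of them. The term $1$ may be omitted when $K\le\tau^{10/3}$. Apply the map $t\mapsto\sqrt{t/T}$ and then Lemma \ref{lem:uniform}. We obtain a uniform set $W$ with $R'\lesssim|W|\le R'$, and it satisfies \eqref{eq:hyp} if $K\le\tau^{10/3}$.

Since $T/K^3\le R'v^2$, Lemma \ref{lem:halasz} and \eqref{eq:glarge} give
\[
T^\eta(R'v)^2\lesssim(R'v)^2+\frac{T^{1/2}}{K^2}\sum_{m\le2K}\frac{\cB_m(W)}{m^{1/2}}.
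\]
If $K\le\tau^{10/3}$, the last term is $\lesssim TR'/K^3\le(R'v)^2$ by Proposition \ref{prop:bilinear}. If $K>\tau^{10/3}$, the trivial bound $\cB_m(W)\le R'^2$ shows that it is $\ll T^{1/2}K^{-3/2}R'^2\le(R'v)^2$. In both cases $T^\eta\lesssim1$, a contradiction. This proves \eqref{eq:count} and the theorem.\qed

\begin{proof}[Proof of Corollaries \ref{cor:six} and \ref{cor:high}]
Corollary \ref{cor:six} follows by integrating Theorem \ref{thm:main} against $e^{6V}$ over $0\le V\le\log T$. The bound for the eighth moment follows from it and the twelfth moment bound $T^{2+\eps}$ by H\"older's inequality.

Let $M(X)$ be the measure of the set of $t\in[0,T]$ with $|\zeta(\frac12+it)|>X$. By \cite[Theorem 8.2]{Ivic}, every exponent pair $(k,l)$ with $k>0$ gives
\[
M(X)\lesssim TX^{-6}+T^{(k+l)/k}X^{-2(1+2k+2l)/k}.
\]
We use $(\frac{129}{280}+\eps,\frac{247}{490})$. This is the $B$-transform of Heath-Brown's pair $(\frac1{245},\frac{269}{280}+\eps)$ from \cite{HB17}; see also \cite{TY}. The second term becomes $T^{1891/903}X^{-11484/903}$. Take its geometric mean with the bound $T^{25/21}X^{-6}$ from Theorem \ref{thm:main}, with weights $\frac{301}{337}$ and $\frac{36}{337}$. For $1\le X\le T$ this gives
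\[
M(X)\lesssim TX^{-6}+T^{2-17/7077}X^{-12}.
\]
Only $X\lesssim T^{13/84}$ occurs, by \cite{Bou}. So the first term contributes $\lesssim T^{27/14}$ to the twelfth moment, and the result follows.
\end{proof}

\section{Proof of Proposition \ref{prop:bilinear}}\label{sec:bilinear}

Write $\phi=\phi_m$. On $[\frac14,4]^2$ we have $\phi_{ub}\asymp1$, and $m^2(\phi_{ub}-1)$ has bounded derivatives. With $z=\log(b/u)$, differentiation of \eqref{eq:phi} gives
\begin{equation}\label{eq:curvature}
\partial_u\partial_b\log\phi_{ub}=\frac{m^2\cosh2z-\sinh^2z}{ub\,(m^2+\sinh^2z)^2}\asymp\frac1{m^2}.
\end{equation}
We measure the concentration of $W$ at scale $s$ by
\[
E(s)=\frac{Tn(s)}{Rs}=\frac{K^3v^2n(s)}s.
\]
This compares $n(s)$ with the count for $R$ evenly spaced points. By \eqref{eq:hyp},
\begin{equation}\label{eq:basic}
E(s)\ll K\max(1,G/s)\quad(s>0),\qquad n(s)\ll\tau^5K^{-3/2}\quad(s\le G).
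\end{equation}

\subsection{Reduction to pairs}

Let $\ell\in[\tau^{12},G]$ be a scale, to be chosen in Section \ref{sec:choice}, and put
\begin{equation}\label{eq:L}
L=L(\ell)=\frac\ell{\max\{n(\ell),E(mT/\ell)\}}.
\end{equation}
The function
\[
h(u)=\frac T\ell\sum_{w\in W}\varrho\Big(\frac{T(u-w)}\ell\Big)
\]
has frequencies $|\xi|\le T/\ell$. Write $h=h_0+\sum_rh_r$, where $r$ runs over the numbers $2^j\ell\le G$ with $j\ge0$, and $\widehat h_r(\xi)=\psi(r\xi/T)\widehat h(\xi)$. Then
\[
|h_r(u)|\ll\frac Tr\sum_{w\in W}\Big(1+\frac{T|u-w|}r\Big)^{-2},
\]
and $h_0$ satisfies the same bound with $G$ in place of $r$. Therefore
\begin{equation}\label{eq:hnorms}
\|h_0\|_\infty\ll KR,\qquad\|h_r\|_2^2\le\|h_r\|_1\|h_r\|_\infty\ll RTn(r)/r.
\end{equation}
Fix a smooth $\chi_0\ge0$ that equals $1$ on $[1,2]$ and is supported in $[\frac12,3]$. Define
\[
\cI_r=\sum_{b,b'\in W}\Big|\int\chi_0(u)h_r(u)e^{iQ(\phi(u,b')-\phi(u,b))}\rd u\Big|.
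\]

\begin{lem}\label{lem:pairs}
We have $\cB_m(W)^2\lesssim m^{-1}RL\,\big(KR^2+\max_r\cI_r\big)$.
\end{lem}

\begin{proof}
Put $H=mT/\ell$. Partition $[1,\infty)$ into intervals $I$ of length $\ell/T$, and also into intervals $J$ of length $H/T$. Keep only those that meet $W$. For $u,w\in I$ and $b,c\in J$,
\[
e^{iQ\phi(w,c)}=e^{iQ(\phi(w,b)+\phi(u,c)-\phi(u,b))}\exp\Big(iQ\int_u^w\!\int_b^c\phi_{ub}\Big).
\]
Since $Q|I||J|=2$, the last factor has bounded derivatives as a function of $(w/|I|,c/|J|)$. On $I\times J$ it is thus a Fourier series in the functions $e^{\pi i(jw/|I|+j'c/|J|)}$. The coefficients are $O((1+|j|+|j'|)^{-3})$, uniformly in $I$, $J$, $u$ and $b$. For each $(j,j')$, absorb these exponentials into $\beta$ and $\beta'$, and put
\[
A_I(b)=\sum_{w\in W\cap I}\beta_we^{iQ\phi(w,b)},\qquad B_J(u)=\sum_{c\in W\cap J}\beta'_ce^{iQ\phi(u,c)}.
\]
Average over $(u,b)\in I\times J$, sum over $I$ and $J$, and apply the Cauchy--Schwarz inequality. We obtain
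\begin{equation}\label{eq:cs}
\cB_m(W)^2\ll\sup_{\beta,\beta'}\Big(\frac TH\sum_I\int_{\bigcup J}|A_I|^2\Big)\Big(\frac T\ell\sum_J\int_{\bigcup I}|B_J|^2\Big).
\end{equation}

Integration by parts gives $\int\chi_0(b)e^{iQ(\phi(w,b)-\phi(w',b))}\rd b\ll(1+Q|w-w'|)^{-2}$. As $n(m)\ll1$, it follows that $\sum_I\int\chi_0|A_I|^2\ll R$. Likewise $\sum_J\int\chi_0|B_J|^2\ll R$. So the first factor in \eqref{eq:cs} is $\ll TR/H=R\ell/m$. By uniformity there are $\lesssim R/n(H)$ intervals $J$. Estimating $A_I$ trivially, we see that the first factor is also
\[
\lesssim\frac R{n(H)}\,Rn(\ell)=\frac{R\ell}m\cdot\frac{n(\ell)}{E(H)}.
\]
The smaller of the two bounds is $RLn(\ell)/m$.

Uniformity also gives $h\gtrsim Tn(\ell)/\ell$ on $\bigcup I$. So the second factor is
\[
\lesssim\frac1{n(\ell)}\sum_J\int\chi_0h|B_J|^2\ll\frac1{n(\ell)}\Big(R\|h_0\|_\infty+\sum_r\cI_r\Big).
\]
The lemma follows from \eqref{eq:hnorms}.
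\end{proof}

Since $T=K^3v^2R$, Proposition \ref{prop:bilinear} follows if we can choose $\ell$ so that
\begin{equation}\label{eq:goal}
L\ll v^2\qquad\text{and}\qquad L\cI_r\lesssim Kv^2R^2\quad\text{for every }r.
\end{equation}

\subsection{The pairs as points in the plane}

Let $S=[0,1]\times[1,2]$, and let $S^*$ be the concentric square of side $2$. We write $B(x,\delta)$ for a disc and $\|\nu\|$ for the total mass of a measure $\nu$. The following inequality is proved in the appendices.

\begin{prop}\label{prop:restriction}
Let $\Phi(u,x)$ be a real function on $[\frac14,4]\times S^*$ with bounded derivatives, such that
\begin{equation}\label{eq:hormander}
|\det(\nabla_x\Phi_u,\nabla_x\Phi_{uu})|\gg1.
\end{equation}
Let $\Lambda\ge2$ and $\Lambda^{-1/2}\le\delta_0\le1$. Let $\nu$ be a finite positive measure on $S$ such that, for all $x$, $u$ and $p$,
\begin{gather*}
\nu(B(x,\Lambda^{-1}))\le\omega,\qquad\nu(B(x,\delta))\le\Omega\delta\quad(\Lambda^{-1/2}\le\delta\le\delta_0),\\
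\nu\{x':|\Phi_u(u,x')-p|\le\delta_0\}\le\Theta\delta_0.
\end{gather*}
Then, for every $f\in L^2$ supported in $[\frac12,3]$,
\[
\int\Big|\int f(u)e^{i\Lambda\Phi(u,x)}\rd u\Big|\rd\nu(x)\ll_\eps\Lambda^{-1/2+\eps}\|f\|_2\|\nu\|^{1/2}\Big((\Lambda^2\Theta^2\omega)^{1/6}+(\Lambda\Omega^2)^{1/4}\Big).
\]
The implied constant depends on $\Phi$ only through the stated bounds.
\end{prop}

Put $E_r=E(mT/r)$.

\begin{lem}\label{lem:Ir}
Suppose that $\tau(T/r)^{1/2}\le y\le T/(mr)$. Then
\[
L\cI_r\lesssim R^2\Big(1+(RT^2X_1)^{1/6}+(KT^{1/2}X_2)^{1/2}\Big),
\]
where
\[
X_1=L^6m^5r^{-7}n(r)^4E_r^3E(y)^2,\qquad X_2=L^2m^2r^{-3/2}n(r)E_r\,n(y).
\]
\end{lem}

\begin{proof}
The frequencies of $h_r$ have size $T/r\ge T^{2/5}$. The phase in $\cI_r$ is $Q(b'-b)$ times a function with bounded derivatives whose $u$-derivative is $\asymp1$. So a pair makes a negligible contribution unless $|b'-b|\asymp m/r$. By symmetry we may take $b'>b$. Split the range of $b'-b$ into $O(m^2)$ consecutive intervals $[\kappa,\kappa(1+m^{-2}))$. To a pair in one of these intervals attach the point
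\[
x=(x_1,x_2)=\Big(m^2\Big(\frac{b'-b}\kappa-1\Big),\,b\Big)\in S,
\]
and let $\nu_\kappa$ be the counting measure on these points. Put
\[
\Lambda=\frac{Q\kappa}{m^2}\asymp\frac T{m^2r},\qquad\text{so that }\Lambda\gg\tau^{12}.
\]
We may write
\[
Q(\phi(u,b')-\phi(u,b))=Q\kappa u+\Lambda\Phi(u,x)+c(x),
\]
where $\Phi(1,x)=0$ and
\[
\Phi_u(u,x)=(m^2+x_1)\int_0^1\phi_{ub}\big(u,x_2+\sigma\kappa(1+x_1m^{-2})\big)\rd\sigma-m^2.
\]
Since $m^2(\phi_{ub}-1)$ has bounded derivatives, so does $\Phi$. For the same reason, $\Phi_u$ differs from $(m^2+x_1)\phi_{ub}(u,x_2)-m^2$ by $O(\kappa)=o(1)$ in $C^2$. The determinant in \eqref{eq:hormander} is therefore
\[
(m^2+x_1)\,\phi_{ub}^2\,\partial_u\partial_b\log\phi_{ub}+o(1)\asymp1,
\]
by \eqref{eq:curvature}. We also have $\partial_{x_1}\Phi_u\asymp1$.

Up to a negligible error, only the frequencies $\xi$ of $h_r$ with $|\xi+Q\kappa|\le C\Lambda$ contribute, where $C$ is a large constant. Let $h_{r,\kappa}$ be the projection of $h_r$ onto these frequencies, and let $f_\kappa(u)=\chi_0(u)e^{iQ\kappa u}h_{r,\kappa}(u)$. Consecutive values of $Q\kappa$ differ by $\Lambda$, so the frequency windows have bounded overlap. By \eqref{eq:hnorms},
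\begin{equation}\label{eq:sums}
\sum_\kappa\Lambda^{-1}\|f_\kappa\|_2^2\ll m^2Rn(r),\qquad\sum_\kappa\|\nu_\kappa\|\ll Rn(mT/r)=mR^2E_r/r.
\end{equation}

We apply Proposition \ref{prop:restriction} with $\delta_0=mry/T$, which lies in the required range. If $x$ is confined to a disc of radius $\delta$, then $b$ lies in an interval of length $2\delta$. For each $b$, the point $b'$ then lies in an interval of length $O(\delta/(mr))$. Hence
\[
\nu_\kappa(B(x,\delta))\ll n(\delta T)\,n\Big(\frac{\delta T}{mr}\Big).
\]
For $\delta=1/\Lambda$ this is $\ll n(m^2r)n(m)\ll m^2n(r)$. For $\delta\ge\Lambda^{-1/2}$ we have $\delta T\ge G$, so that $n(\delta T)\ll KR\delta$. Finally, for each $b$ the condition $|\Phi_u-p|\le\delta_0$ confines $x_1$ to an interval of length $O(\delta_0)$. This leaves $O(n(y))$ choices of $b'$. We may thus take
\[
\omega\ll m^2n(r),\qquad\Omega\ll KRn(y),\qquad\Theta\ll\frac{Rn(y)}{\delta_0}=\frac{R^2E(y)}{mr}.
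\]
Sum over $\kappa$, using the Cauchy--Schwarz inequality and \eqref{eq:sums}. Apart from a negligible term,
\[
\cI_r\lesssim\Big(\frac{m^3R^3n(r)E_r}r\Big)^{1/2}\bigg[\Big(\frac{T^2R^4E(y)^2n(r)}{m^4r^4}\Big)^{1/6}+\Big(\frac{T^{1/2}KRn(y)}{mr^{1/2}}\Big)^{1/2}\bigg].
\]
Multiplying by $L$ gives the lemma.
\end{proof}

\subsection{Choosing the scales}\label{sec:choice}

Recall that $T=\tau^{42}$, $v^2=\tau^{16}$ and $G=\tau^{21}K^{1/2}$. By Lemma \ref{lem:Ir}, condition \eqref{eq:goal} holds if $L\ll\tau^{16}$ and if, for each $r$, some admissible $y$ gives
\begin{equation}\label{eq:X}
X_1\ll K^9\tau^{-14},\qquad X_2\ll K\tau^{11}.
\end{equation}
For $\ell\le r\le G$ we have
\begin{equation}\label{eq:facts}
n(r)\ll r/L,\qquad E_r\ll r/L,\qquad E_r\ll K^2/m.
\end{equation}
The first two bounds follow from \eqref{eq:doubling} and \eqref{eq:L}. The third follows from \eqref{eq:basic}, since $Gr\le TK$. Note also that $L(\ell)\le\ell$, and that $L(\ell)\asymp L(\ell')$ when $\ell\asymp\ell'$.

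\smallskip\noindent\emph{Case 1: $\tau\le K\le\tau^{10/3}$.}
By \eqref{eq:basic} we have $L(G)\gg G/\max(\tau^5K^{-3/2},K^2)\ge\tau^{16}$. Hence we can choose $\ell\in[\tau^{12},G]$ with $L\asymp\tau^{12}$. Take $y=\min(G,T/(mr))$. This is admissible because $r\ge\tau^{12}$ and $T/(m^2r)\gg\tau^{12}$. By \eqref{eq:facts} and \eqref{eq:basic},
\[
X_2\ll L^{1/2}m^2E_r^{1/2}n(y)\ll\tau^6\cdot m^{3/2}K\cdot\tau^5K^{-3/2}\ll K\tau^{11}.
\]
If $y=G$, then $E(y)\ll K$, and so
\[
X_1\ll L^{-1}m^5K^2\ll K^7\tau^{-12}\le K^9\tau^{-14}.
\]
If $y=T/(mr)<G$, then $E(y)\ll KGmr/T\ll K^{5/2}r\tau^{-21}$. We bound $n(r)^2E_r^3$ by $(r/L)^5$, and the remaining factor $n(r)^2$ by \eqref{eq:basic}. This gives
\[
X_1\ll Lm^5\cdot\tau^{10}K^{-3}\cdot K^5\tau^{-42}\ll K^7\tau^{-20}.
\]
So \eqref{eq:X} holds.

\smallskip\noindent\emph{Case 2: $1\le K<\tau$.}
If $L(\tau^{18})\le\tau^{16}$, take $\ell=\tau^{18}$. Otherwise choose $\ell\in[\tau^{16},\tau^{18}]$ with $L\asymp\tau^{16}$. Take $y=\ell$. This is admissible because $\ell(r/T)^{1/2}\ge\tau^3$ and $mr\ell/T\le2K^{3/2}\tau^{-3}\le1$. By \eqref{eq:L} we have $n(y)\le\ell/L$ and $E(y)\le K^3\tau^{16}/L$. Thus \eqref{eq:facts} gives
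\[
X_2\ll m^2E_r\,\ell r^{-1/2}\ll K^3\tau^9\le K\tau^{11}
\]
and
\[
X_1\ll m^5(E_r/r)^3K^6\tau^{32}.
\]
If $L\asymp\tau^{16}$, we use $E_r/r\ll1/L$ to get $X_1\ll K^{11}\tau^{-16}$. If $\ell=\tau^{18}$, we use $E_r\ll K^2/m$ and $r\ge\tau^{18}$ to get $X_1\ll K^{14}\tau^{-22}$. Both bounds are at most $K^9\tau^{-14}$.

This proves \eqref{eq:X} in all cases, and with it Proposition \ref{prop:bilinear}.\qed

\appendix

\section{The weighted restriction inequality}\label{app:restriction}

We prove Proposition \ref{prop:restriction}. In both appendices, the symbol $\lesssim$ and the word negligible refer to $\Lambda$ in place of $T$. Put $\Delta=\Lambda^{-1/2}$ and $p_u(x)=\Phi_u(u,x)$.

Covering $S$ by discs of radius $\Delta$ shows that $\|\nu\|\ll\Omega/\Delta$. The claimed bound is therefore $\gg\Delta\|f\|_2\|\nu\|$. So we may assume that $\Lambda$ is large, and we may ignore pointwise errors of size $O(\Delta\|f\|_2)$ in the inner integral. By \eqref{eq:hormander}, the maps $x\mapsto(\Phi_u,\Phi_{uu})(u,x)$ are uniformly bi-Lipschitz on discs of a small fixed radius. After splitting $\nu$ into $O(1)$ pieces, we may assume that it is supported in a disc $D$ such that these maps are bi-Lipschitz on $4D\subset S^*$. Fix a smooth $\chi_1\ge0$ that equals $1$ on $2D$ and is supported in $3D$.

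\subsection{Wave packets}

Choose a smooth real function $a$ supported in $[-1,1]$ with $\sum_{j\in\Z}a(z-j)^2=1$. For $\theta\in\Delta\Z$, expand $f(u)a((u-\theta)/\Delta)$ in a Fourier series on $|u-\theta|\le\pi\Delta$. This gives
\[
f(u)=\sum_{\theta,j}c_{\theta,j}\,\Delta^{-1}a\Big(\frac{u-\theta}\Delta\Big)e^{-ij(u-\theta)/\Delta},\qquad\sum_{\theta,j}|c_{\theta,j}|^2\ll\Delta\|f\|_2^2.
\]
Let $F_{\theta,j}(x)$ be the integral of the $(\theta,j)$ term against $e^{i\Lambda\Phi(u,x)}$. The function
\[
z\mapsto\Lambda\Phi(\theta+\Delta z,x)-\Lambda\Phi(\theta,x)-zp_\theta(x)/\Delta
\]
has bounded derivatives on $[-1,1]$. Hence, for every $C$,
\[
F_{\theta,j}(x)\ll_C|c_{\theta,j}|\,(1+|p_\theta(x)/\Delta-j|)^{-C}.
\]
We may discard the terms with $|j|$ beyond a large multiple of $1/\Delta$, and then those with $|c_{\theta,j}|\le\Lambda^{-2}\|f\|_2$. The rest fall into $O(\log\Lambda)$ dyadic classes according to $|c_{\theta,j}|$. It suffices to treat one class.

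By homogeneity, suppose that the class has $N$ members, all with $|c_{\theta,j}|\asymp1$. From now on all sums over $\theta$ and $j$ are restricted to this class. Put $F_\theta=\sum_jF_{\theta,j}$ and $F=\sum_\theta F_\theta$. We have $1\le N\ll\Lambda$ and $(N\Delta)^{1/2}\ll\Delta\|f\|_2$. So it is enough to prove that
\begin{equation}\label{eq:class}
\int|F|\rd\nu\lesssim(N\Delta\|\nu\|)^{1/2}\Big((\Lambda^2\Theta^2\omega)^{1/6}+(\Omega/\Delta)^{1/2}\Big).
\end{equation}

Let $w$ be the convolution of $\varrho$ with $(1+z^2)^{-1}$. Then $w(z)\asymp(1+z^2)^{-1}$, and $\widehat w$ is supported in $[-1,1]$. We count the packets through a point by means of
\[
\gamma_\theta(p)=\sum_jw(p/\Delta-j),\qquad g_\theta(x)=\gamma_\theta(p_\theta(x)),\qquad g=\sum_\theta g_\theta.
\]
For each $\theta$ that occurs, and for $x,x'\in4D$,
\begin{equation}\label{eq:gprops}
|F_\theta|\ll g_\theta,\qquad\Lambda^{-1}\ll g_\theta\ll1,\qquad g_\theta(x')\ll\Big(1+\frac{|p_\theta(x)-p_\theta(x')|}\Delta\Big)^2g_\theta(x).
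\end{equation}
Also $\int_{4D}g\rd x\ll N\Delta$. The next lemma is a form of refined decoupling, and is proved in Appendix \ref{app:decoupling}.

\begin{lem}\label{lem:decoupling}
We have $\int|\chi_1F|^6g^{-2}\rd x\lesssim N\Delta$.
\end{lem}

\subsection{Counting incidences}

\begin{lem}\label{lem:incidence}
We have $\int g\rd\nu\lesssim N\Delta\Theta+(N\|\nu\|\Omega)^{1/2}$.
\end{lem}

\begin{proof}
Let $\nu_u$ be the image of $\nu$ under $p_u$, so that $\int g\rd\nu=\sum_\theta\int\gamma_\theta\rd\nu_\theta$. Both $\sum_\theta\|\gamma_\theta\|_1$ and $\sum_\theta\|\gamma_\theta\|_2^2$ are $O(N\Delta)$. Split $\nu_\theta$ using the multiplier $\chi(\delta_0\xi)$. The low-frequency part is a function bounded by $O(\Theta)$, and these parts contribute $O(N\Delta\Theta)$ in all. Since $\widehat\gamma_\theta$ is supported in $|\xi|\le1/\Delta$, the high-frequency parts contribute
\[
\ll(N\Delta)^{1/2}\Big(\sum_\theta\int_{1/\delta_0\le|\xi|\le1/\Delta}|\widehat\nu_\theta(\xi)|^2\rd\xi\Big)^{1/2}.
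\]
It therefore suffices to show, for $\Delta\le\delta\le\delta_0$, that
\begin{equation}\label{eq:radon}
\sum_\theta\int_{1/\delta\le|\xi|\le2/\delta}|\widehat\nu_\theta(\xi)|^2\rd\xi\ll\Delta^{-1}\|\nu\|\Omega.
\end{equation}
By Sobolev's inequality,
\[
|\widehat\nu_\theta(\xi)|^2\ll\Delta^{-1}\int_{|u-\theta|\le\Delta}\big(|\widehat\nu_u(\xi)|^2+\Delta^2|\partial_u\widehat\nu_u(\xi)|^2\big)\rd u.
\]
As $\Delta|\xi|\le2$, each of the two terms is $\ll|\int A(u,x)e^{-i\xi p_u(x)}\rd\nu(x)|^2$, with $A=1$ or $A=\Phi_{uu}$. Sum over $\theta$, insert smooth majorants for the ranges of $u$ and of $|\delta\xi|\asymp1$, and expand the square.

In the variables $(u,\delta\xi)$, the phase $\xi(p_u(x)-p_u(x'))$ is $|x-x'|/\delta$ times a function with bounded derivatives. The gradient of this function is $\gg1$, by the bi-Lipschitz property. Integrating by parts, we bound the left side of \eqref{eq:radon} by
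\[
\ll\frac1{\Delta\delta}\iint\Big(1+\frac{|x-x'|}\delta\Big)^{-3}\rd\nu(x)\rd\nu(x')\ll\frac{\|\nu\|\,\Omega\delta}{\Delta\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:restriction}]
The Fourier transform of $\chi_1F$ decays rapidly outside a disc of radius $O(\Lambda)$. So, for $x\in D$ and up to a negligible error,
\[
|F(x)|^6\ll\Lambda^2\int|\chi_1F(x')|^6(1+\Lambda|x-x'|)^{-10}\rd x'.
\]
Divide by $g(x)^2$ and integrate against $\nu$. By \eqref{eq:gprops} and Lemma \ref{lem:decoupling},
\[
\int|F|^6g^{-2}\rd\nu\lesssim\Lambda^2\omega N\Delta.
\]
If the first term in Lemma \ref{lem:incidence} is the larger, then H\"older's inequality gives
\[
\int|F|\rd\nu\le\Big(\int|F|^6g^{-2}\rd\nu\Big)^{1/6}\Big(\int g\rd\nu\Big)^{1/3}\|\nu\|^{1/2}\lesssim(N\Delta\|\nu\|)^{1/2}(\Lambda^2\Theta^2\omega)^{1/6}.
\]
Otherwise $\int|F|\rd\nu\ll\int g\rd\nu\lesssim(N\|\nu\|\Omega)^{1/2}$. This proves \eqref{eq:class}.
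\end{proof}

\section{Refined decoupling}\label{app:decoupling}

We use the theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD} in the following form. Take arcs of length $\asymp1/A$, with bounded overlap, on the parabola $\{(z,z^2):|z|\le1\}$. If $\widehat G_i$ is supported within $A^{-2}$ of the $i$-th arc, then
\begin{equation}\label{eq:BD}
\Big\|\sum_iG_i\Big\|_{L^6(\R^2)}^6\ll_\eps A^\eps\Big(\sum_i\|G_i\|_{L^6(\R^2)}^2\Big)^3.
\end{equation}
We apply it in short steps, in the manner of Pramanik and Seeger \cite{PS}.

\begin{proof}[Proof of Lemma \ref{lem:decoupling}]
For a dyadic interval $I$, let $F_I$ and $g_I$ be the sums of $F_\theta$ and $g_\theta$ over $\theta\in I$. Omitting the intervals that contain no $\theta$ from our class, put
\[
\mathcal M(\delta)=\sum_{|I|=\delta}\int|\chi_1F_I|^6g_I^{-2}\rd x.
\]
We must bound $\mathcal M(4)$. For $a_i\ge0$ and $b_i>0$, H\"older's inequality gives
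\begin{equation}\label{eq:holder}
\Big(\sum a_i^2\Big)^3\le\Big(\sum b_i\Big)^2\sum a_i^6b_i^{-2}.
\end{equation}
With the Cauchy--Schwarz inequality, this shows that splitting each $F_I$ and $g_I$ into $n$ parts costs at most a factor $n^3$. We call this the trivial bound.

Let $A\asymp\Lambda^\eps$ be a power of two. We claim that, up to a negligible error,
\begin{equation}\label{eq:step}
\mathcal M(\delta)\ll_\eps A^\eps\mathcal M(\delta/A)\qquad(A^3\Delta\le\delta\le A^{-3}).
\end{equation}
Granting this, use the trivial bound to pass from $\delta=4$ to $\delta=A^{-3}$. Apply \eqref{eq:step} at most $1/\eps$ times, until $\delta<A^3\Delta$. Then use the trivial bound again to reach the individual $\theta$. By \eqref{eq:gprops},
\[
\mathcal M(4)\ll_\eps A^{O(1)}\Big(\Lambda^{-1}+\sum_\theta\int_{4D}|F_\theta|^6g_\theta^{-2}\rd x\Big)\ll A^{O(1)}N\Delta,
\]
as required.

To prove \eqref{eq:step}, fix $I$ of length $\delta$ and centre $u_0$. Write $u=u_0+\delta z$, so that $|z|\le1$ on the packets making up $F_I$. On $4D$ use the coordinates
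\[
Y=(Y_1,Y_2)=\big(\Lambda\delta\,\Phi_u(u_0,x),\ \tfrac12\Lambda\delta^2\,\Phi_{uu}(u_0,x)\big).
\]
Their Jacobian is constant up to bounded factors. By Taylor's theorem,
\[
\Lambda\big(\Phi(u,x)-\Phi(u_0,x)\big)=Y_1z+Y_2z^2+\Psi(z,Y),
\]
where each $Y$-derivative of $\Psi$ of order $j\ge1$ is $\ll_j\Lambda\delta^3(\Lambda\delta^2)^{-j}\le A^{-3j}$.

Cover the $Y$-plane by squares $B$ of side $\asymp A^3$ with bounded overlap. Take smooth functions $\chi_B\ge0$ adapted to them, with $\sum_B\chi_B^6=1$. For each dyadic $I'\subset I$ of length $\delta/A$, put
\[
G_{I'}=\chi_B\,\chi_1\,e^{-i\Lambda\Phi(u_0,\cdot)}F_{I'}.
\]
As a function of $Y$, this is an integral, over $z$ in an interval of length $O(1/A)$, of multiples of $e^{i(Y_1z+Y_2z^2)}\chi_B\chi_1e^{i\Psi}$. The factor $\chi_B\chi_1e^{i\Psi}$ is supported in $B$, and its derivatives of order $j$ are $O_j(A^{-3j})$. So, after a negligible modification, $\widehat G_{I'}$ is supported within $A^{-2}$ of the arc of the parabola corresponding to $I'$. Thus \eqref{eq:BD} applies to these functions.

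On $B$, the point $x$ varies by $O(A^3/(\Lambda\delta^2))$, and $p_{u_0}(x)$ varies by $O(A^3/(\Lambda\delta))$. For $\theta\in I$, the function $p_\theta-p_{u_0}$ has gradient $O(\delta)$. Hence $p_\theta$ varies by $O(A^3/(\Lambda\delta))=O(\Delta)$ on $B$. By \eqref{eq:gprops}, each $g_{I'}$ is then comparable on $B$ to a constant $b_{I'}$. Combining \eqref{eq:BD} with \eqref{eq:holder} gives, up to a negligible error,
\[
\int\chi_B^6|\chi_1F_I|^6g_I^{-2}\rd x\ll_\eps A^\eps\sum_{I'\subset I}\int\chi_B^6|\chi_1F_{I'}|^6g_{I'}^{-2}\rd x.
\]
Summing over $B$ and $I$ proves \eqref{eq:step}.
\end{proof}

\end{document}
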